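\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\var}{\varepsilon}
\newcommand{\ud}{\,{\rm d}}
\newcommand{\dt}{\frac{{\rm d}}{{\rm d}t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[Core collapse for the Vlasov--Poisson--Landau system]
{Core collapse on the relaxation time scale for the gravitational Vlasov--Poisson--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a spherical self-gravitating system of finite mass and negative energy, governed by the Vlasov--Poisson--Landau equation with Coulomb collisions of strength $\var$. We prove that its core collapses. For every classical solution, the depth of the central potential reaches a positive power of $T/\var$ before time $T$, as soon as $T$ exceeds a fixed multiple of the relaxation time $1/\var$. No smallness, closeness to a steady state or uniform regularity is assumed. In particular no global solution stays bounded, and in the limit $\var\to0$ the potential becomes infinite within finitely many relaxation times. This time scale is optimal. The proof combines a truncated $H$ theorem with a universal lower bound on the entropy produced during a bounded number of crossing times.
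\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about what replaces the trend to equilibrium when the particles of a collisional gas attract each other. We work with the basic kinetic equation of stellar dynamics, for an isolated spherical cluster and for data of any size. The main tool is a lower bound on the entropy production. A bound cluster cannot be close to local equilibrium for long, because the tail of a Maxwellian would escape from it. We show that it produces a definite amount of entropy during most time intervals of fixed length, unless its central potential is extremely deep. Only a finite amount of entropy is available, and so the core has to collapse.

\subsection{The problem and its motivation}

For gases and plasmas in a periodic box, convergence to equilibrium is well understood near a Maxwellian \cite{Guo02,Guo12,MN}, and in the large under a priori bounds \cite{DV}. For external confining potentials we refer to \cite{CDHMMS,HJL}. Mouhot and Neumann \cite[Section 3.3]{MN} obtained exponential convergence in the presence of a repulsive self-consistent potential of any intensity. They observed that their method covers gravitation only when the interaction is weak, since the field energy then has the wrong sign.

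When gravitation is not weak, physicists expect the opposite behaviour. Encounters between stars keep feeding the unbound part of the velocity distribution, so that a cluster evaporates \cite{Amb,Spi}. Its centre contracts and heats up while it loses energy. This is the \emph{gravothermal catastrophe} of Antonov \cite{Ant} and Lynden-Bell and Wood \cite{LBW}. H\'enon \cite{Hen}, Cohn \cite{Cohn} and Lynden-Bell and Eggleton \cite{LBE} found, by formal and numerical studies of reduced models, that the central density diverges after finitely many relaxation times. This \emph{core collapse} is a cornerstone of the theory of globular clusters \cite[Chapter 7]{BT}.

To our knowledge it has not been proved for the kinetic equation, even in the weak form that bound solutions cannot remain bounded. Blow-up is known for drift-diffusion models of the same situation \cite{BN}. In the kinetic equation, neither of the two mechanisms causes collapse by itself. Without collisions, smooth solutions are global \cite{Pfa} and large families of clusters are stable \cite{LMR}. Without spatial dependence, the Landau equation does not blow up \cite{GS}. Recent blow-up results for the inhomogeneous Boltzmann equation, such as \cite{JSWZZ}, concern very hard potentials and no gravitation.

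The difficulty is that the entropy production vanishes on all local Maxwellians, while nothing bounds the density from above or the temperature from below. The cluster may consist of cold thin shells in free fall, inside which collisions are arbitrarily frequent. Our estimates are designed to be insensitive to such states.

\subsection{The model}

We study the system
\begin{equation}\label{VPL}
\partial_t f+v\cdot\nabla_x f-\nabla_x\phi\cdot\nabla_v f=\var\,Q(f),\qquad
\phi=-\frac1{|x|}*\rho,\qquad \rho=\int f\ud v,
\end{equation}
for $x,v\in\R^3$, with initial datum $\fin$. The Landau--Coulomb operator is
\[
Q(f)=\nabla_v\cdot\int a(z)\,(f_*\nabla f-f\,\nabla f_*)\ud v_*,\qquad
a(z)=\frac{\Pi(z)}{|z|},\qquad z=v-v_*,
\]
where $\Pi(z)$ is the orthogonal projection on $z^\perp$ and a star means evaluation at $v_*$. The entropy production of a function $g\ge0$ of the velocity is
\[
D(g)=\frac12\iint\frac{|\Pi(z)(g_*\nabla g-g\,\nabla g_*)|^2}{|z|\,g\,g_*}\ud v\ud v_*,
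\]
the integrand being zero where $gg_*=0$. We consider solutions on $[0,T]$ with the following properties.

\begin{itemize}
\item[{\bf H1.}] (\underline{Classical solution}) The function $f$ is non-negative. It is continuous together with $\nabla_{t,x,v}f$ and $\nabla_v^2f$, and these functions are $O((1+|x|+|v|)^{-12})$ on $[0,T]\times\R^6$. The implied constant never enters our estimates.
\smallskip
\item[{\bf H2.}] (\underline{Spherical symmetry}) $f(t,Ox,Ov)=f(t,x,v)$ for all $O\in O(3)$.
\smallskip
\item[{\bf H3.}] (\underline{Bound system}) The mass and the energy, which are conserved, are
\[
\iint f\ud x\ud v=1,\qquad \frac12\iint|v|^2f\ud x\ud v+\frac12\int\rho\,\phi\ud x=-1.
\]
\end{itemize}

Assumption {\bf H3} only means that the energy is negative. Indeed, choose units of mass, length and speed with $m=\ell c^2$, and measure time in units of $\ell/c$ and $f$ in units of $m/(\ell c)^3$. Then \eqref{VPL} keeps its form, with $\var/m$ in place of $\var$, and
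\begin{equation}\label{scale}
\iint D(f)\ud x\ud t\quad\text{is unchanged.}
\end{equation}
Under {\bf H3} the crossing time of the cluster is of order one and its relaxation time is $1/\var$. For $N$ stars, $\var$ is of order $N^{-1}\log N$.

We write $M(t,r)$ for the mass in the ball $\{|x|<r\}$, and
\[
U(t)=-\phi(t,0)=\|\phi(t)\|_{L^\infty},\qquad h_0=\iint\fin\log_+\fin\ud x\ud v .
\]

\subsection{Main results}

\begin{theorem}\label{theo:main}
There is a universal constant $C_*$ with the following property. Let $0<\var\le\var_0$, and let $f$ be a solution of \eqref{VPL} satisfying {\bf H1-H2-H3} on $[0,T]$, where
\[
T\ \ge\ C_*\,\frac{1+h_0}{\var}.
\]
Then
\[
\sup_{0\le t\le T}U(t)\ \ge\ c\,\Big(\frac T\var\Big)^{1/31},
\]
where $c>0$ depends only on $\var_0$ and on upper bounds for $h_0$ and $\iint|x|^2\fin$.
\end{theorem}

The central density and the phase-space density grow with $U$, since
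\begin{equation}\label{compare}
\sup_{r>0}\frac{M(t,r)}{r^3}\ge c\,U(t)^3,\qquad \|f(t)\|_{L^\infty}\ge c\,U(t)^{3/2}
\end{equation}
with a universal $c>0$. Thus, for any $\var>0$, every spherical solution of negative energy either ceases to be classical in finite time or concentrates without limit at the centre, at least at a polynomial rate. The next theorem identifies the time scale of the collapse.

\begin{theorem}\label{theo:time}
Let $f$ be a solution of \eqref{VPL} satisfying {\bf H1-H2-H3} on $[0,T]$.
\begin{itemize}
\item[(i)] $U(t)\le C\|\fin\|_{L^\infty}^{2/3}$ as long as $\var t\le(16\pi\|\fin\|_{L^\infty})^{-1}$, with $C$ universal.
\item[(ii)] If $\var$ is small enough in terms of $\fin$ and $\var T\ge C_*(1+h_0)$, then $U(t)\ge\var^{-1/16}$ at some time $t$ with $\var t\le C_*(1+h_0)$.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks:}

1. In the slow time $\tau=\var t$ and in the limit $\var\to0$, the potential stays bounded up to a positive time and becomes infinite before $\tau=C_*(1+h_0)$. This is the core collapse in finitely many relaxation times predicted for large clusters. It is obtained without orbit averaging, isotropy or self-similarity.
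\smallskip

2. We do not prove that a singularity forms in finite time for a \emph{fixed} $\var$, although we expect it. The exponent $1/31$ is certainly not optimal, and spherical symmetry is essential to the proof. The constants are not explicit, because Lemma~\ref{lem:warm} uses compactness.
\smallskip

3. Both theorems are a priori statements, and we do not discuss the Cauchy problem. For the local theory with large data see \cite{HST} in the absence of a field, and \cite{Fly} for a periodic plasma.
\smallskip

4. Several tools come from earlier work. We use Bony's functional \cite{Bony}, which Cercignani \cite{Cer} combined with the entropy production in one space dimension. We write $D$ as a Dirichlet form on collision spheres, as in \cite{Vil,GS}. We also use the spreading argument behind Maxwellian lower bounds \cite{PW}, a monotone quantity of Morawetz type, the point selection familiar from blow-up analysis, and Ambrosio's superposition principle \cite{AC}.

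\subsection{Outline of the article}

In Section~\ref{sec:main} we deduce the theorems from three propositions. Section~\ref{sec:coll} contains the estimates on the collision operator. In Section~\ref{sec:traj} we represent the solution by approximate collisionless trajectories, with an error that involves no bound on the density. Section~\ref{sec:low} is devoted to the lower bound on the entropy production. The letter $C$ denotes universal constants unless otherwise stated.

\section{Proof of Theorems~\ref{theo:main} and \ref{theo:time}}\label{sec:main}

We set $r=|x|$, $e=x/r$, $v_r=v\cdot e$, $v_\perp=v-v_re$ and $s=|v_\perp|$. By {\bf H2}, $f(t,x,\cdot)$ is invariant under rotations about $e$, and $\nabla\phi=Me/r^2$. The collisionless characteristics satisfy
\begin{equation}\label{char}
\dot r=v_r,\qquad \dot v_r=\frac{s^2}r-\frac{M(t,r)}{r^2},\qquad \dot s=-\frac{s\,v_r}r .
\end{equation}
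We have $U=\int r^{-1}\ud M$, and the potential energy is $-W$ with $W=\int Mr^{-1}\ud M$. Hence {\bf H3} gives
\begin{equation}\label{basic}
1\le W\le U,\qquad \iint|v|^2f\ud x\ud v\le2U,\qquad \frac{M(t,r)}r\le U .
\end{equation}

The first proposition contains an $H$ theorem which ignores the small values of $f$, and hence the entropy carried away by escaping particles. For $\delta\in(0,1)$ let $f^\delta=\omega(f)$, where
\[
\omega(u)=u^2(2\delta-u)/\delta^2\quad(0\le u\le\delta),\qquad \omega(u)=u\quad(u\ge\delta).
\]
Note that $\omega$ is $C^1$ and $0\le f-f^\delta\le\delta$.

\begin{proposition}\label{prop:ent}
We have
\begin{align}
\var\int_0^T\!\!\int D(f^\delta)\ud x\ud t&\le16+\log(1/\delta)+h_0+64\pi\,\var\,\delta\,T,\label{trunc}\\
S:=\var\int_0^T\!\!\int D(f)\ud x\ud t&\le h_0-\iint f(T)\log f(T)\ud x\ud v.\label{H}
\end{align}
\end{proposition}

The second proposition represents $f$ by curves which almost solve \eqref{char}.

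\begin{proposition}\label{prop:traj}
Assume $U\le\Lambda$ on $[0,T]$ with $T\ge1$, and let $\eta,r_0\in(0,1)$. There is a probability measure $P$ on absolutely continuous curves $\gamma=(r,w,q):[0,T]\to[0,\infty)\times\R^2$ with the following properties.
\begin{itemize}
\item[(i)] For each $t$, the law of $\gamma(t)$ can be coupled with $f(t)\ud x\ud v$ in such a way that $r=|x|$, $|w-v_r|\le3\eta$ and $|q-s|\le3\eta$.
\item[(ii)] For almost every curve and almost every time,
\begin{equation}\label{ode}
\dot r=w+e_0,\qquad \dot w=\frac{q^2}r-\frac{M(t,r)}{r^2}+e_1,\qquad \dot q=-\frac{qw}r+e_2,
\end{equation}
with $|e_0|\le3\eta$.
\item[(iii)] The error $\err=(|e_1|+|e_2|)\one_{r\ge r_0}$ satisfies
\[
\frac1T\iint_0^T\err\ud t\ud P\le C\,\frac{\eta\Lambda^{1/2}}{r_0}
+\frac C{\eta^2}\Big(\frac ST+\frac\Lambda{r_0}\sqrt{\frac{\var S}T}\Big).
\]
\end{itemize}
\end{proposition}

To detect the curves that leave the cluster or enter it at high speed, we use
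\[
\psi_\pm(r,w)=\min\{1,(r-1)_+\}\,\min\{1,(\pm w-2r^{-1/2})_+\}.
\]
The \emph{defect} of a curve on a time interval $I$ is
\[
\Delta(\gamma,I)=\int_I\Big(\err+\Big|\dt\psi_+\Big|+\Big|\dt\psi_-\Big|\Big)\ud t .
\]
The third proposition is the heart of the matter. Its lower bound does not depend on $\Lambda$.

\begin{proposition}\label{prop:low}
There are universal constants $\zeta,\delta_0,c_1>0$ such that the following holds. Let $P$ be as in Proposition~\ref{prop:traj}, with $\eta\le\zeta$ and $r_0=2^{-9}(3\Lambda)^{-5/2}$. Let $I\subset[0,T]$ be an interval of length $800$ such that
\begin{equation}\label{goodI}
\int\Delta(\gamma,I)\ud P\le\zeta^2(3\Lambda)^{-3/2}.
\end{equation}
Then $\int_I\int D(f^\delta)\ud x\ud t\ge c_1$ for all $\delta\le\delta_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Set $X=T/\var$ and $\Lambda=X^{1/31}$. Since $U\ge1$, it suffices to show that $U\le\Lambda$ on $[0,T]$ is impossible when $X$ is large in terms of $\var_0$, $h_0$ and $\iint|x|^2\fin$. Constants denoted by $C_0$ may depend on these quantities. We take $C_*\ge1$, so that $X^{1/2}\le T\le\var_0X$.

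\Step1 By \eqref{basic}, $\iint|v|^2f\le2\Lambda$ and
\[
\Big(\iint|x|^2f(T)\Big)^{1/2}\le\Big(\iint|x|^2\fin\Big)^{1/2}+T\sqrt{2\Lambda}.
\]
Gaussians minimize $\iint f\log f$ for a given second moment, so \eqref{H} yields $S\le C_0\log X$. We apply Proposition~\ref{prop:traj} with $\eta=\Lambda^{-5}$ and $r_0=2^{-9}(3\Lambda)^{-5/2}$. Since $\var/T=\Lambda^{-31}$ and $T\ge\Lambda^{31/2}$, we get
\begin{equation}\label{errsmall}
\iint_0^T\err\ud t\ud P\le C_0\,T\Lambda^{-2}\log\Lambda .
\end{equation}

\Step2 At points where $r\ge1$ and $w\ge2r^{-1/2}$, equation \eqref{ode} and $M\le1$ give $\dot r\ge-3\eta$ and
\[
\dt(w-2r^{-1/2})\ge-\frac1{r^2}+\frac w{r^{3/2}}-\err-3\eta\ge-\err-3\eta .
\]
Hence $\dt\psi_+\ge-\err-6\eta$. In the same way $\dt\psi_-\le\err+6\eta$. As $0\le\psi_\pm\le1$, the total variation of each of them is at most $1+2\int_0^T(\err+6\eta)\ud t$. With \eqref{errsmall} this gives
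\[
\int\Delta(\gamma,[0,T])\ud P\le C_0\,T\Lambda^{-2}\log\Lambda .
\]

\Step3 Take $\lfloor T/800\rfloor$ disjoint intervals of length $800$ in $[0,T]$. If $X$ is large, then $\eta\le\zeta$, and by Step~2 at least half of these intervals satisfy \eqref{goodI}. Propositions~\ref{prop:low} and \ref{prop:ent} give
\[
\frac{c_1}{3200}\,\var T\le16+\log(1/\delta)+h_0+64\pi\,\delta\,\var T .
\]
We fix a universal $\delta\le\delta_0$ with $64\pi\delta\le c_1/6400$, and find $\var T\le C(1+h_0)$. This is a contradiction if $C_*>C$.
\end{proof}

\begin{proof}[Proof of \eqref{compare} and of Theorem~\ref{theo:time}]
The first inequality in \eqref{compare} follows from $U=\int_0^\infty Mr^{-2}\ud r$ and $M\le1$. For the second, the usual interpolation inequalities and \eqref{basic} give
\[
U\le C\|\rho\|_{L^{5/3}}^{5/6}\le C\|f\|_{L^\infty}^{1/3}\Big(\iint|v|^2f\Big)^{1/2}\le C\|f\|_{L^\infty}^{1/3}U^{1/2}.
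\]
Since $a=\nabla^2|z|$, we have $\sum\partial_i\partial_ja_{ij}=-8\pi\delta_{z=0}$, and therefore $Q(f)=(a*f):\nabla_v^2f+8\pi f^2$. By the maximum principle, $\|f(t)\|_{L^\infty}\le2\|\fin\|_{L^\infty}$ for the times considered in (i), and (i) follows from \eqref{compare}. Part (ii) is Theorem~\ref{theo:main} on the interval $[0,C_*(1+h_0)/\var]$, because $2/31>1/16$.
\end{proof}

\section{Estimates on the collision operator}\label{sec:coll}

\subsection{The truncated entropy}

\begin{proof}[Proof of Proposition~\ref{prop:ent}]
Define $\beta$ and $\Gamma$ by
\[
\beta''=(\omega')^2/\omega,\quad\beta(0)=\beta'(0)=0,\qquad\Gamma(u)=\int_0^uu'\beta''(u')\ud u'.
\]
We have $\beta''\le16/\delta$ on $[0,\delta]$ and $\beta''(u)=1/u$ for $u\ge\delta$. Consequently
\[
0\le\beta(u)\le u\,\big(16+\log_+(u/\delta)\big),\qquad u\,\Gamma(u)-\omega(u)^2\le8\delta u .
\]
Integrating by parts and using $\sum\partial_i\partial_ja_{ij}=-8\pi\delta_{z=0}$, we find, with $g=f^\delta$,
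\begin{align*}
\int\beta'(f)\,Q(f)\ud v&=-\int\beta''(f)\,(a*f)\nabla f\cdot\nabla f\ud v+8\pi\int f\,\Gamma(f)\ud v,\\
D(g)&=\int\frac{(a*g)\nabla g\cdot\nabla g}g\ud v-8\pi\int g^2\ud v .
\end{align*}
Now $\beta''(f)\nabla f\otimes\nabla f=\nabla g\otimes\nabla g/g$, and $a*f\ge a*g$ as matrices. The transport terms preserve $\iint\beta(f)$, so
\begin{equation}\label{dbeta}
\dt\iint\beta(f)\ud x\ud v\le-\var\int D(f^\delta)\ud x+64\pi\,\var\,\delta .
\end{equation}
This proves \eqref{trunc}.

As $\delta\to0$, the function $\beta(u)-u(\beta'(\delta)-\log\delta-1)$ tends to $u\log u$ and is dominated by $Cu(1+|\log u|)$. The integrands of $D(f^\delta)$ and $D(f)$ agree where $f,f_*>\delta$. Thus \eqref{H} follows from \eqref{dbeta} and conservation of mass.
\end{proof}

\subsection{Collision spheres}

In the rest of this section $g\ge0$ is an integrable function of $v$ such that $\sqrt g$ is locally Lipschitz. This holds for $f(t,x,\cdot)$ and $f^\delta(t,x,\cdot)$ by {\bf H1}. A unit vector $e$ is fixed, $z_r=z\cdot e$, and $g(E)$ stands for $\int_Eg\ud v$.

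Write $v=V+\frac12|z|\sigma$ and $v_*=V-\frac12|z|\sigma$ with $\sigma\in\mathbb S^2$. A \emph{collision sphere} is the set of pairs $(v,v_*)$ with given $V$ and $|z|$. The quantity $|v|^2+|v_*|^2$ is constant on it. In these variables,
\begin{equation}\label{Dsph}
D(g)=8\iint|z|^{-3}\,\big|\nabla_\sigma\sqrt{gg_*}\big|^2\ud V\ud z .
\end{equation}
If $E\subset\mathbb S^2$ has relative area at least $\theta$, Poincar\'e's inequality gives $\int u^2\le C_\theta(\int_Eu^2+\int|\nabla_\sigma u|^2)$. Applying this to $u=\sqrt{gg_*}$ on each sphere, we obtain the following lemma.

\begin{lemma}\label{lem:sph}
Let $\cA,\cA'$ be sets of pairs, with $|z|\le L$ on $\cA$. Assume that every collision sphere which meets $\cA$ has a proportion at least $\theta>0$ of its area in $\cA'$. Then
\[
\iint_{\cA}gg_*\le C_{L,\theta}\Big(\iint_{\cA'}gg_*+D(g)\Big).
\]
\end{lemma}

The next lemma will control the effect of collisions on trajectories.

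\begin{lemma}\label{lem:weight}
Let $\Theta=|z|^{-1}$ if $|z|>1$, and $\Theta=|z|\min\{1,s+s_*\}^2$ if $|z|\le1$. If $g$ is invariant under rotations about $e$, then
\[
\iint gg_*\,\Theta\le C\Big(\iint gg_*\,z_r^2+D(g)\Big).
\]
\end{lemma}

\begin{proof}
Let $\Theta_1=\min\{|z|^2,|z|^{-1}\}$. We first show that $\iint gg_*\Theta\le C\iint gg_*\Theta_1$. Only the region $|z|\le1$ has to be considered. Fix $v_r,v_{*r},s,s_*$ with $|z_r|\le1$, set $\Sigma=s+s_*$, and average over the angle between $v_\perp$ and $v_{*\perp}$. For half of the angles, $\Sigma/\sqrt2\le|z|\le\Sigma+1$. So the average of $\Theta_1$ is at least $c\min\{\Sigma^2,\Sigma^{-1}\}$. On the other hand, the proportion of angles with $|z|\le1$ is at most $C/\Sigma$. So the average of $\Theta\one_{|z|\le1}$ is at most $C\min\{\Sigma^2,\Sigma^{-1}\}$.

Next, Poincar\'e's inequality along the meridians of the band $|\sigma\cdot e|\le h/2$ gives, for $0<h\le1$,
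\[
\int_{\mathbb S^2}u^2\le C\int_{|\sigma\cdot e|\ge h/4}u^2+Ch^2\int_{\mathbb S^2}|\nabla_\sigma u|^2 .
\]
We take $u=\sqrt{gg_*}$ and $h=\min\{1,|z|^{-1}\}$, and multiply by $\Theta_1$. Since $\Theta_1\one_{|\sigma\cdot e|\ge h/4}\le16z_r^2$ and $\Theta_1h^2\le|z|^{-3}$, the lemma follows from \eqref{Dsph}.
\end{proof}

\subsection{Pairs with distinct velocities}

Fix $R\ge1$ and $\alpha\in(0,1)$, and let $b=\alpha/40$. We define
\begin{align*}
G(g)&=\iint_{|v|,|v_*|\le R}gg_*\,\one_{|z|\ge\alpha},\\
B(g)&=\iint_{|v|,|v_*|\le9R}gg_*\,\one_{|z_r|\ge b},\\
N(g)&=\iint_{2R\le|v|\le9R,\ |v_*|\le9R}gg_*\,\one_{|z_r|\ge b}.
\end{align*}
The following lemma says that a distribution with a velocity spread must produce entropy or contain fast particles. The last term accounts for the tails of very cold Maxwellians.

\begin{lemma}\label{lem:warm}
For every $\vartheta>0$ there is $C_\vartheta=C(\vartheta,R,\alpha)$ such that
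\[
G(g)\le C_\vartheta\big(D(g)+N(g)\big)+\vartheta\,B(g).
\]
\end{lemma}

\begin{proof}
Constants in this proof depend on $R$ and $\alpha$, and $B_L$ is the ball $\{|v|\le L\}$. Suppose that $G(g_n)>n(D(g_n)+N(g_n))+\vartheta B(g_n)$. By homogeneity we may assume $g_n(B_{6R})=1$. Then $G(g_n)\le1$ and $D(g_n)\to0$. We pass to subsequences freely.

Assume first that $g_n(B_{6R}\setminus B_{3R})$ is bounded below. Then
\[
G(g_n)\le g_n(B_R)^2\le C\,g_n(B_R)\,g_n(B_{6R}\setminus B_{3R}).
\]
On the collision sphere of a pair in $(B_{6R}\setminus B_{3R})\times B_R$, the larger of the two speeds lies in $[2R,9R]$, and $|z_r|\ge|z|/2\ge b$ on half of the sphere. Lemma~\ref{lem:sph} gives $G(g_n)\le C(N(g_n)+D(g_n))$, a contradiction.

Hence $g_n\one_{B_{6R}}$ converges weakly to a probability measure whose support $Z$ lies in $B_{3R}$. We claim that $Z$ is a single point. Let $p\ne p_*$ belong to $Z$, and let $p',p'_*$ be antipodal on the sphere with diameter $[p,p_*]$. This sphere lies in $B_{5R}$. For small $\varrho$, Lemma~\ref{lem:sph} gives
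\[
g_n(B(p,\varrho/10))\,g_n(B(p_*,\varrho/10))\le C_\varrho\big(g_n(B(p',\varrho))+D(g_n)\big).
\]
Thus $p'\in Z$, and $Z$ contains the whole sphere. Now let $p,p_*$ realize the diameter $2\ell$ of $Z$, so that $Z\supset V+\ell\,\mathbb S^2$ for some $V$. If $\sigma_1,\sigma_2$ are orthonormal, the sphere with diameter $[V+\ell\sigma_1,V+\ell\sigma_2]$ contains $V+\ell(\sigma_1+\sigma_2)$. The diameter of $Z$ is then at least $(1+\sqrt2)\ell$, which proves the claim.

Write $Z=\{p\}$ and $\mu_n=g_n(B_{6R}\setminus B(p,\alpha/10))$, so that $\mu_n\to0$. On at least half of any collision sphere with $|z|\ge\alpha$, both velocities lie outside $B(p,\alpha/10)$. By Lemma~\ref{lem:sph},
\[
G(g_n)\le C(\mu_n^2+D(g_n)).
\]
Moreover $g_n(B(p,\alpha/20))\to1$. A last use of Lemma~\ref{lem:sph} gives, for large $n$,
\[
\mu_n\le2\iint_{B_{6R}\times B_{6R}}g_ng_{n*}\one_{|z|\ge\alpha/20}\le C(B(g_n)+D(g_n)).
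\]
So $G(g_n)\le CD(g_n)+C\mu_nB(g_n)$, again a contradiction.
\end{proof}

\section{Approximate trajectories}\label{sec:traj}

In this section we prove Proposition~\ref{prop:traj}. We use the superposition principle \cite[Theorem~3.4]{AC} in the following form. Let $(\mu_t)$ be a narrowly continuous family of probability measures on $\R^d$ solving $\partial_t\mu+\nabla\cdot(\mathbf b\mu)=0$, where $\mathbf b$ is a Borel vector field with $\int_0^T\int|\mathbf b|\ud\mu_t\ud t<\infty$. Then there is a probability measure on the absolutely continuous integral curves of $\mathbf b$ whose marginal at each time $t$ is $\mu_t$.

\Step1 We regularize in velocity. Let $\kappa(u)=\eta^{-1}\kappa_1(u/\eta)$, where $\kappa_1$ is a fixed smooth probability density supported in $[-1,1]$. Let $\xi(s)=\eta\,\xi_1(s/\eta)$, where $\xi_1$ is a fixed smooth function with $0\le\xi_1'\le1$, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. Set
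\[
k_\pm(w,q;x,v)=\kappa\big(w-v_r\mp\xi(s)\big)\,\kappa\big(q-s+\xi(s)\big),\qquad k=\tfrac12(k_++k_-).
\]
Let $\mu_t$ be the probability measure with density $n(t,r,w,q)=4\pi r^2\int kf\ud v$ for $r>0$, where $x$ is any point with $|x|=r$. It satisfies (i).

The shifts $\pm\xi(s)$ are the important point. Cold matter lies near the axis $s=0$, where $w$ has variance $s^2$ plus a constant. The law of $w$ for such matter is then determined, up to second order, by its mass, momentum and energy, which collisions conserve.

For $\Phi\in C_c^\infty(\R^3)$ we test \eqref{VPL} against $\Psi=\iint\Phi(|x|,w,q)\,k\ud w\ud q$. This function is the average of
\[
\Phi\big(r,\ v_r\pm\xi(s)+u,\ s-\xi(s)+u'\big)
\]
over the sign and over $(u,u')$ with law $\kappa\otimes\kappa$. Its derivative along \eqref{char} is $O((1+|v|^2)/|x|)$, so the origin causes no difficulty.

\Step2 By \eqref{char}, the transport terms contribute to the equation for $\mu_t$ a drift which is the conditional expectation, given $(r,w,q)$, of
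\[
\Big(v_r,\quad\frac{s^2}r-\frac M{r^2}\mp\xi'(s)\frac{sv_r}r,\quad-(1-\xi'(s))\frac{sv_r}r\Big).
\]
It is integrable by {\bf H1}. On the support of $k$ we have $|w-v_r|\le3\eta$ and $|q-s|\le3\eta$, and also $s\,\xi'(s)\le2\eta$. So this drift has the form \eqref{ode}, with $|e_0|\le3\eta$ and with the other two errors bounded by $C\eta(|w|+|q|+\eta)/r$. By \eqref{basic}, these errors account for the first term in (iii).

\Step3 We turn to the collisions. We have $\nabla_v\Psi=\iint(\partial_w\Phi\,K_1+\partial_q\Phi\,K_2)\ud w\ud q$, with
\[
K_1=\frac12\sum_\pm k_\pm\Big(e\pm\xi'(s)\frac{v_\perp}s\Big),\qquad K_2=k\,(1-\xi'(s))\frac{v_\perp}s .
\]
By the weak form of $Q$, the collisions contribute the flux $(0,J_1,J_2)$, where
\[
J_j=-2\pi r^2\var\iint\frac{\Pi(z)(f_*\nabla f-f\nabla f_*)}{|z|}\cdot\big(K_j(v)-K_j(v_*)\big)\ud v\ud v_* .
\]
This flux is integrable by {\bf H1}. It vanishes where $n=0$, because $|K_j|\le2k$ and $\nabla f=0$ where $f=0$. We add $J_j/n$ to the error $e_j$. The superposition principle then provides a measure $P$ satisfying (i) and (ii).

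It remains to estimate $J_j$. Let $\|\cdot\|_1$ be the $L^1$ norm in $(w,q)$. For $s<\eta$ we have $K_2=0$ and
\[
K_1=\kappa(q)\Big(\frac{\kappa(w-v_r-s)+\kappa(w-v_r+s)}2\,e+\frac{\kappa(w-v_r-s)-\kappa(w-v_r+s)}{2s}\,v_\perp\Big).
\]
Both quotients are smooth even functions of $s$. So the $K_j$ are smooth in $v$, and by scaling $\|\nabla_v^lK_j\|_1\le C\eta^{-l}$ for $l=0,1,2$. The same formula shows that
\[
\nabla_vK_1=-\kappa(q)\,\kappa'(w-v_r)\,{\rm Id},\qquad\nabla_vK_2=0\qquad\text{on the axis }s=0 .
\]
Thus $\nabla_vK_j$ differs from a multiple of the identity by at most $C\eta^{-2}\min\{1,s\}$ in the norm $\|\cdot\|_1$. We integrate along the segment $[v_*,v]$ and use $\Pi(z)z=0$, which gives
\[
\big\|\Pi(z)\big(K_j(v)-K_j(v_*)\big)\big\|_1\le C\min\big\{1,\ \eta^{-2}|z|\min\{1,s+s_*\}\big\}.
\]
The square of the right-hand side is at most $C\eta^{-4}|z|\,\Theta$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:weight},
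\begin{equation}\label{Jbound}
\|J_j\|_1\le C\,r^2\,\var\,\eta^{-2}D(f)^{1/2}\Big(\iint ff_*z_r^2+D(f)\Big)^{1/2}.
\end{equation}

\Step4 We bound the last integral by means of Bony's functional. The continuity equation gives $(\partial_t+v\cdot\nabla_x)M=4\pi r^2\int z_rf_*\ud v_*$. Since $v_r$ is a collision invariant,
\[
\dt\iint fMv_r\ud x\ud v=2\pi\int r^2\iint ff_*z_r^2\ud v\ud v_*\ud x+\iint fM\Big(\frac{s^2}r-\frac M{r^2}\Big)\ud x\ud v .
\]
By \eqref{basic} and $M\le1$, it follows that
\[
\int_0^T\!\!\int_{r\ge r_0}\iint ff_*z_r^2\le\frac{2\sqrt{2\Lambda}+T\Lambda^2}{2\pi r_0^2}\le\frac{CT\Lambda^2}{r_0^2}.
\]
We integrate \eqref{Jbound} in $t$ and in $r\ge r_0$, and recall that $\int_0^T\int D(f)\ud x\ud t=S/\var$. This gives the second term in (iii), and concludes the proof of Proposition~\ref{prop:traj}.\qed

\section{The lower bound on the entropy production}\label{sec:low}

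In this section we prove Proposition~\ref{prop:low}. The constants are chosen in the order $R$, $\alpha$, $\vartheta$, and finally $\zeta$ and $\delta_0$. We repeatedly use the invariance of \eqref{ode} under the reversal $(t,w)\mapsto(-t,-w)$, which exchanges $\psi_+$ and $\psi_-$.

\Step1 We select a time and a scale. Let
\[
A(t)=\sup_{r>0}\frac{M(t,r)^{5/3}}r .
\]
By {\bf H1}, the supremum is attained and $A$ is continuous. Negativity of the energy gives
\[
1\le W\le A\int_0^1M^{-2/3}\ud M=3A .
\]
Let $I'$ be the closed interval of length $400$ with the same midpoint as $I$, and let $d(t)$ be the distance from $t$ to its complement. Let $t_*$ maximize $A^{3/2}d$ on $I'$, and set $A_*=A(t_*)$. Comparison with the midpoint gives $A_*^{3/2}d(t_*)\ge200\cdot3^{-3/2}>26$. Moreover $A\le2^{2/3}A_*$ when $|t-t_*|\le d(t_*)/2$. Together with $M\le1$, this gives
\begin{equation}\label{morrey0}
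M(t,r)\le2(A_*r)^{3/5}\qquad\text{if}\quad|t-t_*|\le13A_*^{-3/2}\quad\text{or}\quad r\ge1/A_* .
\end{equation}

Let $r_*$ realize the supremum at time $t_*$, and set $m_*=M(t_*,r_*)\le1$ and $c_*^2=m_*/r_*$. Then $r_*=m_*^{5/3}/A_*$ and $c_*^2=A_*m_*^{-2/3}$. Since $c_*^2\le\Lambda$ by \eqref{basic}, we obtain
\begin{equation}\label{sizes}
\begin{gathered}
m_*\ge(3\Lambda)^{-3/2},\qquad 2^9r_0\le r_*\le3,\qquad c_*\ge A_*^{1/2}>\tfrac12,\\
\frac{r_*}{c_*}\le A_*^{-3/2},\qquad\frac{(r_*c_*)^3}{m_*}\le A_*^{-3/2}\le6 .
\end{gathered}
\end{equation}

From now on we take $m_*,r_*,c_*$ as units and $t_*$ as the origin of time, keeping the same letters. The measure $P$ now has total mass $1/m_*$, the system \eqref{ode} keeps its form, and
\begin{equation}\label{morrey}
M(0,1)=1,\qquad M(t,r)\le2r^{3/5}\quad\text{for }|t|\le12 .
\end{equation}
We work in the nested regions
\[
\cR_j=\{|t|\le9+j,\quad2^{-6-j}\le r\le2^{1+j}\},\qquad j=0,1,2,3,
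\]
which lie above the radius $r_0$. We call a curve \emph{good} if $\Delta(\gamma,I)\le\zeta$ in the original units. By \eqref{goodI} and \eqref{sizes}, in the new units:
\begin{itemize}
\item the curves which are not good have total mass at most $\zeta$;
\item $\int_I\err\ud t\le2\zeta$ on good curves, and $\iint_I\err\ud t\ud P\le2\zeta$;
\item $|e_0|\le6\zeta$, and $|w-v_r|,|q-s|\le6\zeta$ in the coupling (i);
\item $0\le f-f^\delta\le6\delta$, where $f^\delta$ denotes the rescaled truncation.
\end{itemize}

\Step2 Good curves are slow. We claim that there is a universal $R_0$ such that, on good curves,
\begin{equation}\label{slow}
|w|+|q|\le R_0\qquad\text{whenever }(t,r)\in\cR_2 .
\end{equation}

Let $u=w-4r^{-1/5}$, and suppose that $u\ge3$ at a time $t_1$ when the curve is in $\cR_3$. As long as $u\ge1$ and \eqref{morrey0} applies, we have $\dot r\ge4r^{-1/5}$ and
\[
\dot u\ge-2r^{-7/5}+\tfrac{16}5r^{-7/5}-\err\ge-\err .
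\]
Thus $u\ge2$ and $\dot r\ge1$ during that time.

For this paragraph we return to the original units. The curve moves outwards with speed at least $c_*$, so it reaches the radius $1/A_*$ within a time $A_*^{-3/2}$. Since $|t_1-t_*|\le12A_*^{-3/2}$, the bound \eqref{morrey0} applies until then, and also afterwards. The curve is therefore in $\{r\ge3\}$ at time $t_1+6$. At that time
\[
w\ge2c_*+4A_*^{3/10}r^{-1/5}\ge1+4r^{-1/2},
\]
so that $\psi_+=1$. On the other hand $r(t_1)\le48$, and $\psi_+\ge1/2$ implies $\dot r\ge1/4$. Hence $\psi_+<1/2$ at some time in $[t_1-200,t_1]$. All these times belong to $I$, so $\Delta(\gamma,I)\ge1/2$ and the curve is not good.

By this argument and its time reversal, good curves satisfy $|w|\le3+4\cdot2^{9/5}\le17$ in $\cR_3$. Now let a good curve be in $\cR_2$ at some time, with $q=q_0$. It stays in $\cR_3$ during the next $2^{-14}$ units of time. By the third equation in \eqref{ode}, $|q|\ge|q_0|/3-1$ during that time. The second equation gives $\dot w\ge q^2/16-C-\err$, while $w$ varies by at most $34$. Hence $|q_0|\le C$, and \eqref{slow} is proved. We set $R=R_0+1$.

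\Step3 A cluster confined by \eqref{morrey} cannot fall freely. We call a good curve \emph{radial} if
\[
\int q^2\,\one_{(t,r)\in\cR_0}\ud t\le2\alpha .
\]
Two good curves $\gamma,\gamma'$ \emph{cross sharply} if at some time $r=r'$, $(t,r)\in\cR_0$ and $|w-w'|\ge2\alpha$. We claim that, if $\alpha$ and $\zeta$ are below a universal constant, at least one of the following holds:
\begin{itemize}
\item[(a)] the good curves which are not radial have mass at least $1/100$;
\item[(b)] the pairs which cross sharply have $P\otimes P$ measure at least $1/1000$.
\end{itemize}

Suppose that both fail. Choose $r_1$ with $M(0,r_1)=1/2$, so that $r_1\ge4^{-5/3}$ by \eqref{morrey}. Reversing time if necessary, we may assume that the curves with $r_1\le r(0)\le1$ and $w(0)\le0$ have mass at least $1/4$. Among them, let $\mathcal T$ be the set of radial curves for which the curves crossing them sharply have mass at most $1/10$. Then
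\[
P(\mathcal T)\ge\tfrac14-\zeta-\tfrac1{100}-\tfrac1{100}\ge\tfrac15 .
\]

Fix $\gamma\in\mathcal T$, and let $[0,t_2]\subset[0,9]$ be the largest interval on which $1/64\le r\le2$. There, $\dot w\le64q^2+\err$. Hence $w\le128\alpha+2\zeta$ and $r\le3/2$.

Let $\gamma'$ be a radial curve with $r'(0)<r_1$ which does not cross $\gamma$ sharply. Such curves have mass at least $\frac12-\zeta-\frac1{100}-\frac1{10}\ge\frac14$. We show that
\begin{equation}\label{order}
r'\le r+\tfrac1{128}\qquad\text{on }[0,t_2].
\end{equation}
Otherwise there is an interval on which $y=r'-r$ goes from $0$ to $1/128$ and stays between these values. Both curves are in $\cR_0$ on this interval, and $|w'-w|<2\alpha$ at its beginning. Since $M(t,r')\ge M(t,r)$, we have
\begin{align*}
\dot y&\le w'-w+12\zeta,\\
\dt(w'-w)&\le\frac{q'^2}{r'}+M(t,r)\Big(\frac1{r^2}-\frac1{r'^2}\Big)+\err+\err'\le64q'^2+Cy+\err+\err'.
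\end{align*}
Gronwall's lemma gives $y\le C(\alpha+\zeta)<1/128$, a contradiction. Only the last crossing matters in this argument, so the curves may cross gently any number of times.

By \eqref{order}, $M(t,r+1/128)\ge1/4$. Then \eqref{morrey} forces $r+1/128\ge1/32$, so that $r>1/64$ on $[0,t_2]$. Hence $t_2=9$, and all curves of $\mathcal T$ remain in $(1/64,3/2]$ up to time $9$.

But these curves attract each other. The law of $r(t)$ has no atom, so
\[
\int_{\mathcal T}M(t,r(t))\ud P\ge\tfrac12P(\mathcal T)^2 .
\]
The mean of $M/r^2$ over $\mathcal T$ is thus at least $\frac1{10}\cdot\frac49=\frac2{45}$. Integrating \eqref{ode} twice, we find that the mean of $r(9)$ over $\mathcal T$ is at most
\[
1+9(128\alpha+8\zeta)-\tfrac{81}{45}<0 .
\]
This is absurd, and the claim follows. We now fix a universal $\alpha\le1/72$ for which it holds, and use the functionals $G,B,N$ of Section~\ref{sec:coll} with these values of $R$ and $\alpha$.

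\Step4 We deduce that, for a universal $c_0>0$,
\begin{equation}\label{Glow}
\iint_{\cR_1}G(f)\ud x\ud t\ge c_0 .
\end{equation}

In case (a), \eqref{slow} shows that each non-radial good curve spends a time at least $\alpha/R_0^2$ in $\cR_0$ with $q^2\ge\alpha/18$, hence with $|q|\ge2\alpha$. By property (i), the density
\[
\rho_1=\int f\,\one_{s\ge\alpha,\,|v|\le R}\ud v
\]
has an integral over $\cR_0$ which is bounded below. Two velocities with $s,s_*\ge\alpha$ and $v_\perp\cdot v_{*\perp}\le0$ satisfy $|z|\ge\alpha$. Axial symmetry thus gives $G(f)\ge\rho_1^2/2$, and \eqref{Glow} follows from the Cauchy--Schwarz inequality.

For case (b) we use the following consequence of {\bf H1} and {\bf H2}. If $\Xi$ is a bounded, compactly supported function of $(v_r,s,v_{*r},s_*)$, then
\begin{multline}\label{diag}
\lim_{h\to0}\frac1{2h}\iint_{\cR_1}\int_{||x'|-|x||<h}\iint f(t,x,v)f(t,x',v_*)\,\Xi\ud v\ud v_*\ud x'\ud x\ud t\\
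=\iint_{\cR_1}4\pi r^2\iint ff_*\,\Xi\ud v\ud v_*\ud x\ud t .
\end{multline}
On the left, the components of $v_*$ are taken with respect to $x'$.

If two curves cross sharply, then near the crossing time they are in $\cR_1$, satisfy \eqref{slow}, and have $|w-w'|\ge3\alpha/2$. Since $|\dot r-\dot r'|\le C$, they spend a time at least $h/C$ in this situation with $|r-r'|<h$, for all small $h$. Fatou's lemma and property (i) then bound below the left-hand side of \eqref{diag}, for $\Xi=\one_{|v|,|v_*|\le R}\one_{|z_r|\ge\alpha}$. This proves \eqref{Glow} in case (b).

\Step5 Next we prove that
\begin{equation}\label{BN}
\iint_{\cR_1}B(f)\ud x\ud t\le C,\qquad\iint_{\cR_1}N(f)\ud x\ud t\le C\zeta .
\end{equation}

Let $\chi_1,\chi_2$ be non-negative Lipschitz functions of $(t,r,w,q)$, supported in $\cR_2\times\{|w|+|q|\le20R\}$, with universal bounds. Let $\lambda$ be an odd non-decreasing Lipschitz function which vanishes on $[0,b/4]$ and equals $1$ on $[b/2,\infty)$. For a pair of curves, set
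\[
y=r-r',\qquad F(t)=\lambda(w-w')\,\chi_1(t,\gamma)\,\chi_2(t,\gamma').
\]
If $\zeta$ is small, then $\dot yF\ge b|F|/8$. We integrate $\dot F$ against $\max\{-1,\min\{1,y/h\}\}$ and integrate by parts. This gives
\[
\frac b{8h}\int\one_{|y|<h}|F|\ud t\le\int|\dot F|\ud t .
\]
By \eqref{ode} and \eqref{morrey}, $|\dot F|\le C(1+\err+\err')$ when both curves are in the supports of their cut-off functions, and $\dot F=0$ otherwise. Let $m_j(t)$ be the mass of the curves which are in the support of $\chi_j$ at time $t$. Then $m_j(t)\le M(t,8)\le C$, and therefore
\[
\frac1h\iiint\one_{|y|<h}|F|\ud t\ud P\ud P\le C\big(\sup_tm_1(t)+\zeta\big).
\]

We choose $\chi_1=\chi_2$ equal to $1$ near $\cR_1\times\{|w|+|q|\le14R\}$. Property (i) and \eqref{diag} then give the first bound in \eqref{BN}. For the second we keep $\chi_2$, and multiply $\chi_1$ by a cut-off which vanishes for $|w|+|q|\le R_0+1/2$ and equals $1$ for $|w|+|q|\ge R$. By \eqref{slow}, only curves which are not good meet its support, so that $m_1\le\zeta$. This proves \eqref{BN}.

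\Step6 We apply Lemma~\ref{lem:warm} to $g=f^\delta(t,x,\cdot)$. Since $0\le f-f^\delta\le6\delta$, we have
\[
G(f)\le G(f^\delta)+C\delta\rho,\qquad B(f^\delta)\le B(f),\qquad N(f^\delta)\le N(f).
\]
Also $\iint_{\cR_1}\rho\ud x\ud t\le C$ by \eqref{morrey}. Combining this with \eqref{Glow} and \eqref{BN}, we obtain
\[
c_0\le C_\vartheta\iint_{\cR_1}D(f^\delta)\ud x\ud t+C\,C_\vartheta\,\zeta+C\vartheta+C\delta .
\]
We fix $\vartheta$, and then $\zeta$ and $\delta_0$, so that the last three terms add up to at most $c_0/2$. By \eqref{scale}, the remaining integral has the same value in the original units, and its time range is contained in $I$. Proposition~\ref{prop:low} follows with $c_1=c_0/(2C_\vartheta)$.\qed

\begin{thebibliography}{99}

\bibitem{Amb} V.~A. Ambartsumian, On the dynamics of open clusters, {\em Uch. Zap. Leningrad. Univ.} 22 (1938), 19--22.

\bibitem{AC} L. Ambrosio, G. Crippa, Continuity equations and ODE flows with non-smooth velocity, {\em Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014), 1191--1244.

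\bibitem{Ant} V.~A. Antonov, Most probable phase distribution in spherical star systems and conditions for its existence, {\em Vestnik Leningrad. Univ.} 7 (1962), 135--146.

\bibitem{BN} P. Biler, T. Nadzieja, Global and exploding solutions in a model of self-gravitating systems, {\em Rep. Math. Phys.} 52 (2003), 205--225.

\bibitem{BT} J. Binney, S. Tremaine, {\em Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, {\em Journ\'ees \'Equations aux D\'eriv\'ees Partielles}, 1987.

\bibitem{CDHMMS} K. Carrapatoso, J. Dolbeault, F. H\'erau, S. Mischler, C. Mouhot, C. Schmeiser, Special macroscopic modes and hypocoercivity, arXiv:2105.04855.

\bibitem{Cer} C. Cercignani, Weak solutions of the Boltzmann equation and energy conservation, {\em Appl. Math. Lett.} 8 (1995), 53--59.

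\bibitem{Cohn} H. Cohn, Late core collapse in star clusters and the gravothermal instability, {\em Astrophys. J.} 242 (1980), 765--771.

\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, {\em Invent. Math.} 159 (2005), 245--316.

\bibitem{Fly} P. Flynn, Local well-posedness of the Vlasov--Poisson--Landau system and related models, preprint, 2023.

\bibitem{GS} N. Guillen, L. Silvestre, The Landau equation does not blow up, {\em Acta Math.} 234 (2025).

\bibitem{Guo02} Y. Guo, The Vlasov--Poisson--Boltzmann system near Maxwellians, {\em Comm. Pure Appl. Math.} 55 (2002), 1104--1135.

\bibitem{Guo12} Y. Guo, The Vlasov--Poisson--Landau system in a periodic box, {\em J. Amer. Math. Soc.} 25 (2012), 759--812.

\bibitem{HJL} L.-B. He, J. Ji, W.-W. Li, Equilibria and linear stability for the Boltzmann equation with radial anharmonic confining potentials, arXiv:2607.20025.

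\bibitem{HST} C. Henderson, S. Snelson, A. Tarfulea, Local existence, lower mass bounds, and a new continuation criterion for the Landau equation, {\em J. Differential Equations} 266 (2019), 1536--1577.

\bibitem{Hen} M. H\'enon, Sur l'\'evolution dynamique des amas globulaires, {\em Ann. Astrophys.} 24 (1961), 369--419.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.

\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el, Orbital stability of spherical galactic models, {\em Invent. Math.} 187 (2012), 145--194.

\bibitem{LBE} D. Lynden-Bell, P.~P. Eggleton, On the consequences of the gravothermal catastrophe, {\em Mon. Not. R. Astron. Soc.} 191 (1980), 483--498.

\bibitem{LBW} D. Lynden-Bell, R. Wood, The gravo-thermal catastrophe in isothermal spheres and the onset of red-giant structure for stellar systems, {\em Mon. Not. R. Astron. Soc.} 138 (1968), 495--525.

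\bibitem{MN} C. Mouhot, L. Neumann, Quantitative perturbative study of convergence to equilibrium for collisional kinetic models in the torus, {\em Nonlinearity} 19 (2006), 969--998.

\bibitem{Pfa} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, {\em J. Differential Equations} 95 (1992), 281--303.

\bibitem{PW} A. Pulvirenti, B. Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, {\em Comm. Math. Phys.} 183 (1997), 145--160.

\bibitem{Spi} L. Spitzer, The stability of isolated clusters, {\em Mon. Not. R. Astron. Soc.} 100 (1940), 396--413.

\bibitem{Vil} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, {\em Arch. Rational Mech. Anal.} 143 (1998), 273--307.

\end{thebibliography}

\end{document}
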